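\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\A{\mathbb A}\def\W{\mathbb W}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\fX{\mathfrak X}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Mat{\mathbf M}
\def\Her{\mathrm{Her}}\def\Nm{\mathrm{Nm}}\def\fin{\mathrm{fin}}
\def\sG{\mathbf G}\def\sH{\mathbf H}\def\sP{\mathbf P}
\def\bE{\mathbf E}\def\bL{\mathbf L}\def\bK{\mathsf K}
\def\sn{\mathsf n}\def\sw{\mathsf w}\def\ii{\mathsf i}
\def\cL{\mathscr L}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cT{\mathcal T}\def\cD{\mathcal D}\def\cC{\mathcal C}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
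\newcommand{\sm}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

\title[Vanishing twists of central $L$-values]{A uniform bound for the number of vanishing twists of central $L$-values on definite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the standard $L$-functions of a definite unitary group of arbitrary rank, twisted by Hecke characters whose infinity type dominates the weight. We show that the number of finite order twists, ramified only at one prime above an odd split prime $p$, for which the central value vanishes is bounded in terms of the level away from $p$. The bound depends neither on the weight nor on the level at $p$, and no ordinarity or slope condition is imposed.
\end{abstract}
\maketitle

\section{Introduction}
Let $E\subset\C$ be an imaginary quadratic field and $p$ an odd prime which splits in $E$ as $\fp\fq$. Let $n\geq1$, and let $\sG$ be the unitary group over $\Q$ of a positive definite Hermitian space of dimension $n$ over $E$. For an irreducible automorphic representation $\sigma$ of $\sG(\A)$, let $a_1(\sigma)\geq\dots\geq a_n(\sigma)$ be the highest weight of $\sigma_\infty$. For a unitary Hecke character $\chi$ of $E$, let $L(z,\sigma\times\chi)$ be the standard $L$-function, of degree $n$ over $E$ and with center $z=1/2$. We call the pair $(\sigma,\chi)$ \emph{admissible} if
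$$
\chi_\infty(x)=(\bar x/|x|)^{n+2t}\quad\text{with an integer $t\geq a_1(\sigma)$.}
$$
Let $\fX_\fq$ be the infinite group of Hecke characters of finite order unramified outside $\fq$. Our main result is as follows.

\begin{thm}\label{MAIN1}
Fix an open compact subgroup $K^p\subset\sG(\A_\fin^p)$ and a non-zero ideal $\mathfrak f$ of $E$ prime to $p$. There exists a constant $N$ such that the following holds for every admissible pair $(\sigma,\chi)$ for which $\sigma^{K^p}\neq0$ and the prime-to-$p$ conductor of $\chi$ divides $\mathfrak f$.
\begin{itemize}
\item[(i)] There are at most $N$ characters $\eta\in\fX_\fq$ with $L(\frac12,\sigma\times\chi\eta)=0$.
\item[(ii)] For each $\eta\in\fX_\fq$ outside a set of at most $N$ elements, there are at most $N$ Dirichlet characters $\omega$ of $p$-power conductor with $L(\frac12,\sigma\times\chi\eta\,(\omega\circ\Nm))=0$.
\end{itemize}
\end{thm}

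The weight of $\sigma$ and its ramification at $p$ are arbitrary; for instance, $\sigma_p$ may be supercuspidal of any depth. Thus the analytic conductor is unbounded, and yet any $N+1$ elements of $\fX_\fq$ contain a non-vanishing twist for every pair, without exception. In particular, the conductor of the first non-vanishing twist is bounded.

For a single elliptic newform, the finiteness of the set of vanishing twists of $p$-power conductor is due to Rohrlich \cite{Roh}. Analytic methods produce a non-vanishing Dirichlet twist in degrees $3$ and $4$ over $\Q$ (\cite{Luo}, \cite{RY}). The problem of bounding the first non-vanishing twist was studied for quadratic twists by Hoffstein and Kontorovich \cite{HK}, whose bounds, in degree at most $3$, are powers of the analytic conductor. In higher degree, finiteness has been obtained from $p$-adic $L$-functions, for one ordinary representation at a time; see \cite{DJR} and, closest to our setting, Eischen \cite{Eis20}. Along a Hida family, the zeros of $p$-adic $L$-functions are controlled in \cite{EPW}. We know of no earlier bound in arbitrary rank that is independent of the weight and of the level at $p$.

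Our constant $N$ is not effective, and we prove nothing about its dependence on $K^p$ or about pairs that are not admissible.

\subsection{Interpolation formula}\label{sec:Int}
Theorem~\ref{MAIN1} is deduced from a uniform bound for Iwasawa $\lambda$-invariants, which we now state. We identify $\C$ with $\C_p$ by a field isomorphism inducing $\fp$ on $E$, and $\sG(\Q_p)$ with $\GL_n(\Q_p)$ by taking $\fp$-components. Let $\psi=\prod_v\psi_v$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi\ii x}$.

The Euler factors of $L(z,\sigma\times\chi)$ at unramified primes are those of the standard base change of $\sigma$ twisted by $\chi$, and the factor at $\fq$ is the Godement--Jacquet factor $L(z,\sigma_p^\vee\otimes\chi_\fq)$. Of the remaining finite factors we use only that their reciprocals are entire. The gamma factors, finite and non-zero at $1/2$, are omitted. For a large finite set $S$ of primes different from $p$, put
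\begin{align}\label{bL}
\bL(z,\sigma\times\chi)=L^{S\cup\{p\}}(z,\sigma\times\chi)\,\gamma(1-z,\pi,\psi_p),\qquad \pi=\sigma_p\otimes\chi_\fq^{-1},
\end{align}
where $\gamma(1-z,\pi,\psi_p)=\epsilon(1-z,\pi,\psi_p)L(z,\pi^\vee)/L(1-z,\pi)$. The quotient $\bL/L$ is entire, so a zero of $L$ is a zero of $\bL$.

Let $\mathcal G=E^\times\backslash\A_{E,\fin}^\times/\prod_{v\nmid p}\cO_{E,v}^\times$. Its quotient by the image of $\cO_{E,\fp}^\times$ has dual $\fX_\fq$, and is the product of $\Z_p$ and a finite group. Let $\rho_1:\mathcal G\to\Z_p$ be the resulting projection. Let $\rho_2$ be the composite of the norm $\mathcal G\to\Z_p^\times$ and a fixed surjection $\Z_p^\times\to\Z_p$. Then $\rho=(\rho_1,\rho_2)$ has finite kernel. For a pair $\zeta=(\zeta_1,\zeta_2)$ of $p$-power roots of unity, set $\eta_\zeta=\zeta_1^{\rho_1}\zeta_2^{\rho_2}$.

\begin{thm}\label{MAIN2}
Fix $K^p$, a unitary Hecke character $\chi$ with $\chi_\infty(x)=(\bar x/|x|)^n$, and a sufficiently large set $S$. There exist an integer $N_0$ and, for each $\sigma$ with $\sigma^{K^p}\ne0$ and $a_1(\sigma)\leq0$, a power series $\cL_\sigma\in\cO_{\C_p}[[X_1,X_2]]$ with the following properties.
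\begin{itemize}
\item[(a)] For every $\zeta$, the function $\bL(z,\sigma\times\chi\eta_\zeta)$ is holomorphic at $1/2$, and
$$
\cL_\sigma(\zeta_1-1,\zeta_2-1)=c(\zeta,\sigma_\infty)\,\bL(\tfrac12,\sigma\times\chi\eta_\zeta),\qquad c(\zeta,\sigma_\infty)\neq0 .
$$
\item[(b)] For every $\zeta_2$, the series $\cL_\sigma(X,\zeta_2-1)$ is not zero.
\item[(c)] For every $x\in\C_p$ with $|x|_p<1$, each of the series $\cL_\sigma(X,x)$ and $\cL_\sigma(x,X)$ either is zero or has at most $N_0$ zeros in the open unit disc.
\end{itemize}
\end{thm}

The new assertion is (c). The ingredients of (a) are the doubling method \cite{GPSR} and the Eisenstein measures of Katz \cite{Katz}, Harris--Li--Skinner \cite{HLS} and Eischen \cite{Eis15}. They have been applied to ordinary families in \cite{EHLS}, to definite groups in \cite{Bou}, and to representations with general types at $p$ by Marcil \cite{Mar}. Assertion (b) comes from a value in the range of absolute convergence, as in \cite{Gre}, \cite{DJR} and \cite{Eis20}. Loeffler \cite{Loe} predicts that such $p$-adic $L$-functions extend over whole deformation spaces, and constructs them for Rankin--Selberg products on $\GL_2$. If one had a power series over a commutative Noetherian ring specializing to all the $\cL_\sigma$, then (c) would follow from the finite generation of the ideal of its coefficients.

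We do not construct such a series. Instead, we regard the doubling kernel at all levels and weights as a single matrix of power series over the non-commutative Iwasawa algebra of $1+p\Mat_n(\Z_p)$. It acts on the space of continuous $p$-adic automorphic forms (cf.\ \cite{Eme}), and $\cL_\sigma$ is its eigenvalue on $\sigma$. The Noetherian property of this algebra, applied to a left ideal, is enough for (c). In constructing the matrix we restrict the Eisenstein series to a modular curve, as Siegel and Serre did with Hilbert Eisenstein series. Hence only elliptic $p$-adic modular forms are needed.

\subsection{Structure of the paper}
In \S2 we fix the groups and the characters, and recall Katz's theorem on CM values. In \S3 we attach an Eisenstein series on $\mathrm U(n,n)$ to a locally polynomial test function. Its values at CM points are computed in two ways: by the spectral decomposition on $\sG$ in \S4, and through the Fourier expansion in \S5. The latter yields the matrix of measures in \S6. The Noetherian argument is given in \S7, and both theorems are proved in \S8. Until \S\ref{sec:Pf1}, the data $K^p$ and $\chi$ are as in Theorem~\ref{MAIN2}.

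\section{Preliminaries}
We write $g^*={}^t\bar g$, and $\Her$ for the space of Hermitian matrices of degree $n$. The idele norm of $E$ is $|\cdot|_E$, and $\varepsilon$ is the quadratic character attached to $E$. An element $x\in E$ has images $x$ and $\bar x$ in $E_\fp=\Q_p$ and $E_\fq=\Q_p$. Unitary and Hermitian matrices over $E\otimes\Q_p$ are identified with their $\fp$-components. Let $\W\subset\C_p$ be the ring of Witt vectors of $\overline{\mathbb F}_p$.

\subsection{Groups and embeddings}
Since $p$ splits, we may assume $\sG=\{g\mid gTg^*=T\}$, where $T$ is diagonal with positive integral entries prime to $p$. Write $E=\Q(\tau_0)$ with $\tau_0=\ii\sqrt D$ and $D$ square-free, and set $Z_0=\tau_0T$. Let
$$
\sw=\sm0{-1_n}{1_n}0,\qquad \sH=\{h\mid h\sw h^*=\sw\},\qquad \sn(b)=\sm{1_n}b0{1_n}\quad(b\in\Her).
$$
Let $\sP\subset\sH$ be the subgroup of matrices $\mathsf p=\sm a*0{a^{*-1}}$, and put $\delta(\mathsf p)=\det a$. With $C=\sm{1_n}{-Z_0}{1_n}{Z_0}$ we have $C\sw C^*=\diag(-2Z_0,2Z_0)$. Hence we get embeddings of $\sG\times\sG$ and of $\SL_2$ into $\sH$:
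$$
\iota(g,g')=C^{-1}\diag(g,g')\,C,\qquad \jmath\left(\sm abcd\right)=\sm{a1_n}{bT}{cT^{-1}}{d1_n}.
$$
The lower blocks of $\iota(g,g')$ are
\begin{align}\label{lower}
c=\tfrac12Z_0^{-1}(g'-g),\qquad d=\tfrac12Z_0^{-1}(g+g')Z_0 .
\end{align}
Moreover $\iota(g,g)\in\sP$ and $\delta(\iota(g,g))=\det g$. The map $(\mathsf p,g)\mapsto\mathsf p\,\iota(g,1)$ is an open embedding of $\sP\times\sG$ into $\sH$. Since $T$ is anisotropic over $E$, every rational maximal isotropic subspace for $\diag(-Z_0,Z_0)$ is the graph of an isometry. Therefore
\begin{align}\label{cosets}
\sH(\Q)=\bigsqcup_{\gamma\in\sG(\Q)}\sP(\Q)\,\iota(\gamma,1).
\end{align}
Viewing $\tau_0$ as an element of $\Z_p^\times$, we set
$$
k_p=\sm1{\tau_0/2}{-1/\tau_0}{1/2}\in\SL_2(\Z_p),\qquad U=-\tfrac12Z_0\in\GL_n(\Z_p).
$$
In $\sH(\Q_p)=\GL_{2n}(\Q_p)$ we have $\jmath(k_p)=C^{-1}\diag(2\cdot1_n,Z_0)$, whence
\begin{align}\label{atp}
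\iota(g,1)\jmath(k_p)=\jmath(k_p)\diag(g,1_n)=\sm{-Z_0}g0{-Z_0^{-1}g}\sw\,\sn(g^{-1}U).
\end{align}
For $\mathsf p=\sm a*0d\in\sP(\Q_p)$, the components of $\delta(\mathsf p)$ at $\fp$ and $\fq$ are $\det a$ and $(\det d)^{-1}$.

\subsection{Level and class representatives}\label{sec:level}
Let $S\not\ni p$ contain the primes dividing $2D\det T$ and the other primes $\ell\neq p$ at which $\chi$ is ramified, and be so large that $K^p\supset\prod_{\ell\notin S\cup\{p\}}\sG(\Z_\ell)$. Shrinking $K^p$ only enlarges the set of $\sigma$. So we assume that $K^p=\prod_\ell K_\ell$, that $K_\ell=\sG(\Z_\ell)$ for $\ell\notin S$, and that $1+k$ is invertible for all $k\in K_\ell$ if $\ell\in S$.

Set $\bK=1+p\Mat_n(\Z_p)$. By weak approximation,
$$
\sG(\A)=\bigsqcup_{i=1}^r\sG(\Q)\,g_i\,\sG(\R)\bK K^p
$$
with elements $g_i$ whose components at $S\cup\{p,\infty\}$ are trivial. The group $\sG(\Q)\cap g_i\sG(\R)\bK K^pg_i^{-1}$ is finite and embeds into the torsion-free group $\bK$, so it is trivial. Thus $\sG(\Q)\backslash\sG(\A)/K^p$ is a disjoint union of $r$ copies of $\sG(\R)\times\bK$. Put $h_{ij}=\iota(g_j,g_i)$.

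\subsection{Hecke characters}
If $\xi$ is a Hecke character with $\xi_\infty(x)=\bar x^\kappa$, then $\xi^{\rm u}=\xi|\cdot|_E^{-\kappa/2}$ is unitary, and $\hat\xi(a)=\xi(a)a_\fq^\kappa$ is a continuous $p$-adic character of $E^\times\backslash\A_{E,\fin}^\times$. Set $\xi_0=\chi|\cdot|_E^{n/2}$.

Take an everywhere unramified Hecke character of infinity type $\bar x^{12}$. A suitable power $\alpha$ of it has infinity type $\bar x^{a}$ with $a\geq12n$, and satisfies $\hat\alpha=(1+x_0)^{\rho_1}$ with $|x_0|_p<1$. Let $\cD$ be the set of all points $(\zeta_1-1,\zeta_2-1)$ and $(x_0,\zeta_2-1)$. To these points we attach the characters
$$
\xi=\xi_0\eta_\zeta\quad(\kappa=n),\qquad\xi=\xi_0\alpha\,\eta_{(1,\zeta_2)}\quad(\kappa=n+a),
$$
respectively. If $\xi$ is attached to $(x_1,x_2)\in\cD$, then
\begin{align}\label{avatar}
\hat\xi=\hat\xi_0\,(1+x_1)^{\rho_1}(1+x_2)^{\rho_2}.
\end{align}
From now on $\xi$ denotes one of these characters. They all agree on the local units away from $p$. Let $\cO$ be the valuation ring of a finite extension of $\W[1/p]$ containing $x_0$ and the values of $\hat\xi_0$.

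\begin{lem}\label{far}
For any $\sigma$ with $\sigma^{K^p}\neq0$, the function $\bL(z,\sigma\times\xi^{\rm u})$ is finite and non-zero for $\Re z>n+1$.
\end{lem}
\begin{proof}
Unitary spherical representations have bounded spherical functions. So the Satake parameters of the base change at an unramified place $v$ have absolute value at most $\Nm(v)^{(n-1)/2}$, and the Euler product in \eqref{bL} converges absolutely. The representation $\pi$ in \eqref{bL} is unitary. By \cite{Tad}, the exponents in its cuspidal support have real parts in $(-n/2,n/2)$. Hence the poles of $L(\cdot,\pi)$ and $L(\cdot,\pi^\vee)$ have real parts in that interval, and the $\gamma$-factor is finite and non-zero.
\end{proof}

\subsection{CM values of elliptic modular forms}
A nearly holomorphic modular form $F$ is a polynomial in $(\Im\tau)^{-1}$ whose coefficients are series in $q=e^{2\pi\ii\tau}$. Let $F^\flat$ denote the constant term of this polynomial. The next statement is a reformulation of results of Katz.

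\begin{prop}\label{Katz}
Let $M\geq3$ be prime to $p$. There exist a $\W$-linear map ${\rm ev}:\W[[q^{1/M}]]\to\W$ and a constant $\Omega\in\C^\times$ with the following property. Let $F$ be a nearly holomorphic modular form of any weight $l$ on $\Gamma(M)\cap\Gamma_1(p^m)$, $m\geq1$, and let $\gamma\in\Gamma(M)$ satisfy $\gamma k_p\equiv1\pmod{p^m}$. Then $F^\flat\in\W[[q^{1/M}]]\otimes_\W\C_p$, and
$$
{\rm ev}(F^\flat)=\Omega^l\,(F|_l\gamma)(\tau_0).
$$
\end{prop}
\begin{proof}
Let $\mathbb V$ be the ring of generalized $p$-adic modular functions of level $M$ over $\W$. These are functions of elliptic curves $A$ over $p$-adic $\W$-algebras, equipped with a level $M$ structure of fixed determinant and an embedding $\phi:\mu_{p^\infty}\to A$. Let $\omega_\phi$ be the differential on $A$ which pulls back to $dt/t$. We use three facts from \cite[Chapter V and \S8.0]{Katz}.
\begin{itemize}
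\item[(1)] The $q$-expansion embeds $\mathbb V$ into $\W[[q^{1/M}]]$ with torsion-free cokernel.
\item[(2)] If $F$ is holomorphic, then $F^\flat\in\mathbb V\otimes\C_p$, and its value at $(A,\phi)$ is the value of the algebraic modular form $F$ at $(A,\omega_\phi,\phi|\mu_{p^m})$.
\item[(3)] If $F$ is the non-holomorphic Eisenstein series $E_2^*$ of weight $2$ and level $1$, then $F^\flat\in\mathbb V$, and the conclusion of (2) holds at ordinary CM curves.
\end{itemize}
A nearly holomorphic form is a polynomial in $E_2^*$ with holomorphic modular coefficients. So (2) holds for all our $F$ at ordinary CM curves.

The curve $A=\C/(\Z\tau_0+\Z)$ has CM by an order which is maximal at the split prime $p$. It has a model over $\W$ with ordinary reduction, and the connected part of its $p$-divisible group is $A[\fp^\infty]$. Its $M$-torsion points and all isomorphisms $\mu_{p^\infty}\cong A[\fp^\infty]$ are defined over $\W$.

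Let $(c,d)$ be the lower row of $\gamma$. Then $(F|_l\gamma)(\tau_0)$ is the value of $F$ at $(A,2\pi\ii\,dz)$ with the embedding $e^{2\pi\ii/p^m}\mapsto(c\tau_0+d)/p^m$, and with a level $M$ structure independent of $\gamma$. Since $(c,d)\equiv(1/\tau_0,1)\pmod{p^m}$ in $\Z_p^2$, the number $c\tau_0+d$ is congruent to $2$ modulo $\fp^m$ and to $0$ modulo $\fq^m$. These embeddings are therefore the restrictions of a single isomorphism $\phi:\mu_{p^\infty}\cong A[\fp^\infty]$. Define $\Omega$ by $2\pi\ii\,dz=\Omega\,\omega_\phi$. Evaluation at $(A,\phi)$ is a map $\mathbb V\to\W$ with the required values. By (1) it has norm at most $1$ for the supremum norm on $q$-expansions. It extends to $\W[[q^{1/M}]]$ by the Hahn--Banach theorem over the discretely valued field $\W[1/p]$.
\end{proof}

\section{Eisenstein series}
\subsection{Test functions}
For a partition $\lambda$ with at most $n$ parts, let $\cP_\lambda$ be the space of matrix coefficients of the polynomial representation of $\GL_n(\C)$ of highest weight $\lambda$. Its elements are homogeneous of degree $|\lambda|$, and $\C[\Mat_n]=\bigoplus_\lambda\cP_\lambda$. Let $\cT_\lambda=\cP_\lambda\otimes C^\infty(\bK)$, a space of functions on $\GL_n(\C)\times\bK$. For $\varphi\in\cT_\lambda$ we set
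$$
\varphi^\flat(k)=\varphi(k,k),\qquad k\in\bK\subset\GL_n(\C_p)=\GL_n(\C).
$$
This is a locally polynomial function on $\bK$. The map $\varphi\mapsto\varphi^\flat$ is injective, since open subsets of $\bK$ are Zariski dense.

\subsection{Construction of sections}
For $\varphi=P\otimes\varphi_p\in\cT_\lambda$ and $s\in\C$, we define a function $f=\otimes_vf_v$ on $\sH(\A)$ such that
$$
f(\mathsf ph)=\xi(\delta(\mathsf p))\,|\delta(\mathsf p)|_E^s\,f(h),\qquad\mathsf p\in\sP(\A),
$$
by the following rules. The definition is extended to $\cT_\lambda$ by linearity.
\begin{itemize}
\item[(i)] For $h\in\sH(\R)$ with lower blocks $c,d$, put $J=cZ_0+d$ and
$$
f_\infty(h)=P\bigl(TJ^{-1}(d-cZ_0)T^{-1}\bigr)\,(\det J)^{-\kappa}\,|\det J|^{-2s}.
$$
\item[(ii)] For $\ell\notin S\cup\{p\}$, $f_\ell=1$ on $\sH(\Z_\ell)$.
\item[(iii)] For $\ell\in S$, $f_\ell$ is supported on $\sP(\Q_\ell)\,\iota(-K_\ell,1)$ and equals $1$ on $\iota(-K_\ell,1)$.
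\item[(iv)] Let $\varphi'=\varphi_p\cdot(\xi_\fq\circ\det)$, extended by zero to $\Mat_n(\Q_p)$, and let $\widehat{\varphi'}(g)=\int\varphi'(b)\psi_p(\tr bg)\,db$. The function $f_p$ is supported on $\sP(\Q_p)\,\sw\,\sn(\Her(\Q_p))$, and $f_p(\sw\sn(b))=\widehat{\varphi'}(bU^{-1})$.
\end{itemize}
The measure on $\Her(\Q_\ell)$ gives volume $1$ to $\Her(\Z_\ell)$ for every prime $\ell$. If $k=\sm abcd\in\SL_2(\R)$ fixes $\tau_0$, then right translation by $\jmath(k)$ multiplies $J$ by $c\tau_0+d$ and the argument of $P$ by $(c\tau_0+d)^{-2}$. Hence
\begin{align}\label{weight}
f_\infty(h\jmath(k))=(c\tau_0+d)^{-l}f_\infty(h),\qquad l=n\kappa+2|\lambda|.
\end{align}

\begin{lem}\label{level}
There is an integer $M\geq3$ prime to $p$, independent of $\xi,\lambda,\varphi$ and $s$, with the following property. Given $\xi$ and $\varphi$, there is an $m$ such that, for all $s,i,j$, the function $h\mapsto f(hh_{ij})$ is right invariant under $\jmath(k)$ whenever $k\in\SL_2(\hat\Z)$ satisfies $k\equiv1\pmod M$ and $k\equiv\sm1*01\pmod{p^m}$.
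\end{lem}
\begin{proof}
Let $\ell\in S$, and let $V_\ell$ be an open group of local units on which $\chi$, and hence every $\xi$, is trivial. Consider the function sending $\mathsf p\,\iota(-k,1)$, $k\in K_\ell$, to $\delta(\mathsf p)V_\ell$, and all other elements to $0$. It is locally constant and $\sP(\Q_\ell)$-equivariant. As $\sP(\Q_\ell)\backslash\sH(\Q_\ell)$ is compact, it is right invariant under an open subgroup, which then fixes every $f_\ell$. The primes outside $S\cup\{p\}$ are dealt with by (ii), since there are finitely many $h_{ij}$. At $p$, the same compactness argument shows that $f_p$ is fixed by an open subgroup independent of $s$. It is also fixed by $\sn(\Her(\Z_p))$, because $\varphi'$ is supported in $\Mat_n(\Z_p)$.
\end{proof}

\subsection{The Eisenstein series}
Set
$$
\Delta(s)=\prod_{\ell\notin S\cup\{p\}}\Delta_\ell(s),\qquad\Delta_\ell(s)=\prod_{t=0}^{n-1}\bigl(1-\varepsilon(\ell)^t\xi_\ell(\ell)\,\ell^{t-2s}\bigr)^{-1},
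$$
and define
$$
\bE(h,s;\xi,\varphi)=\Delta(s)\sum_{\gamma\in\sP(\Q)\backslash\sH(\Q)}f(\gamma h).
$$
This converges absolutely for $\Re s\gg0$. It continues meromorphically to $\C$ as an automorphic form, of moderate growth locally uniformly in $s$ away from the poles (\cite[Chapter IV]{MW}).

\section{Values at CM points: the spectral side}
Let $\sigma^{K^p}\neq0$ and $a_1(\sigma)\leq0$. Then $\sigma_\infty^\vee$ is a polynomial representation; let $\lambda$ be its highest weight. For a smooth automorphic form $u\in\sigma^{K^p}$, the functions
\begin{align}\label{phij}
\varphi_j(k)=u(g_jk^{-1}),\qquad k\in\sG(\R)\times\bK,\quad1\leq j\leq r,
\end{align}
extend uniquely to elements of $\cT_\lambda$. Let $e_\sigma=\pm1$ be the scalar by which $(-1_n)_{\ell\in S}$ acts on $\sigma$.

\begin{prop}\label{spec}
There is a constant $c_\xi\ne0$ depending only on $\xi$ such that, with $z=s+\frac{\kappa-n+1}2$,
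$$
\xi(\det g_i)^{-1}\sum_{j=1}^r\bE(h_{ij}\,\jmath(k_p),s;\xi,\varphi_j)=c_\xi\,e_\sigma\,\bL(z,\sigma\times\xi^{\rm u})\,u(g_i).
$$
\end{prop}
\begin{proof}
We may suppose $\Re s\gg0$. For $\varphi=P\otimes\varphi_p$, put $\Phi(g)=f(\iota(g,1)\jmath(k_p))$. By \eqref{cosets} and the relation $\iota(\gamma g_j,g_i)=\iota(g_i,g_i)\,\iota(g_i^{-1}\gamma g_j,1)$,
\begin{align}\label{kernel}
\xi(\det g_i)^{-1}\,\bE(h_{ij}\jmath(k_p),s;\xi,\varphi)=\Delta(s)\sum_{\gamma\in\sG(\Q)}\Phi(g_i^{-1}\gamma g_j).
\end{align}
The sum is the value at $(g_i,g_j)$ of the kernel of the convolution operator $R(\Phi)$ on $L^2(\sG(\Q)\backslash\sG(\A))$. We compare $R(\Phi)$ with $R(\Phi^0)$, where $\Phi^0$ is the product of $\varphi$, extended by zero, and the characteristic function of $K^p$. Let $\sigma'$ be any irreducible automorphic representation.

By \eqref{lower}, $\Phi_\infty=P$. For $\ell\in S$, $\Phi_\ell$ is the characteristic function of $-K_\ell$. For $\ell\notin S\cup\{p\}$, $\Phi_\ell$ is bi-$K_\ell$-invariant. By the unramified computation of the doubling integral (\cite{GPSR}, \cite[Theorem 3.1]{Li}), $\Delta_\ell(s)\sigma'_\ell(\Phi_\ell)$ is $L_\ell(z,\sigma'\times\xi^{\rm u})$ times the projection to the $K_\ell$-fixed vectors. At $p$, formula \eqref{atp} gives
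$$
\Phi_p(g)=c_\xi\,\xi_\fq(\det g)^{-1}|\det g|_p^{-s}\,\widehat{\varphi'}(g^{-1}),\qquad c_\xi=(\xi_\fp\xi_\fq)(\det(-Z_0)).
$$
Put $\pi=\sigma_p'\otimes(\xi^{\rm u}_\fq)^{-1}$. The local functional equation \cite[Theorem 3.3]{GJ} yields
\begin{align*}
\sigma_p'(\Phi_p)&=c_\xi\int\widehat{\varphi'}(g)\,\pi(g^{-1})\,|\det g|_p^{z+\frac{n-1}2}dg\\
&=c_\xi\,\gamma(1-z,\pi,\psi_p)\int\varphi'(g)\,\pi(g)\,|\det g|_p^{1-z+\frac{n-1}2}dg,
\end{align*}
and the last integral is $\sigma_p'(\varphi_p)$.

Thus $\Delta(s)R(\Phi)=\mathsf D\,R(\Phi^0)$, where $\mathsf D$ acts on the $K^p$-fixed vectors of the $\sigma'$-isotypic space by the scalar $c_\xi e_{\sigma'}\bL(z,\sigma'\times\xi^{\rm u})$. Since $R(\Phi^0)$ has finite rank, \eqref{kernel} is the value at $g_i$ of $\mathsf D$ applied to the Poincar\'e series
$$
\Pi_j(\varphi):g\longmapsto\sum_{\gamma\in\sG(\Q)}\Phi^0(g^{-1}\gamma g_j).
$$
By \S\ref{sec:level}, for $g=g_ik$ with $k\in\sG(\R)\times\bK$ this series has no non-zero term if $i\neq j$, and only the term $\gamma=1$, equal to $\varphi(k^{-1})$, if $i=j$. Hence $\sum_j\Pi_j(\varphi_j)=u$, and the proposition follows by linearity.
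\end{proof}

\section{The Fourier expansion}
For $\tau$ in the upper half plane, put $y=\Im\tau/\sqrt D$ and $g_\tau=\sm{y^{1/2}}{y^{-1/2}\Re\tau}0{y^{-1/2}}$, so that $g_\tau\tau_0=\tau$. Let $h=\jmath(g_\tau)h_{ij}$. Since $h_p=1$, the support of $f_p$ shows that only the big Bruhat cell contributes to $\bE(\sn(b)h,s)$ for $b\in\Her(\A)$. The Fourier coefficient of this function of $b$ at $\beta\in\Her(\Q)$ is therefore a fixed constant times
\begin{align}\label{FC}
\Delta(s)\prod_vW_v(\beta,s),\qquad W_v(\beta,s)=\int_{\Her(\Q_v)}f_v(\sw\sn(b)h_v)\,\psi_v(-\tr\beta b)\,db .
\end{align}

\subsection{The finite places}
By Fourier inversion,
\begin{align}\label{Wp}
W_p(\beta,s)=\varphi'(U\beta).
\end{align}
So we need only consider $\beta$ with $U\beta\in\bK$. Such $\beta$ are invertible.

\begin{lem}\label{Wfin}
For each invertible $\beta$ there are finitely many $c_t\in\W$ and finite ideles $a_t$ of $E$ with trivial components above $p$, depending only on $\beta,i,j$, such that
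$$
\Delta(s)\prod_{\ell\neq p}W_\ell(\beta,s)=\sum_tc_t\,\xi(a_t)\,|a_t|_E^s
$$
for all $\xi$ and $s$. The sum is empty unless $\beta$ lies in a fixed compact subset of $\Her(\A_\fin^p)$.
\end{lem}
\begin{proof}
Let $\ell\notin S\cup\{p\}$. If $h_\ell\in\sH(\Z_\ell)$, then $\Delta_\ell(s)W_\ell(\beta,s)=Q_\beta(\xi_\ell(\ell)\ell^{-2s})$, where $Q_\beta$ is a polynomial with integer coefficients which is $0$ if $\beta$ is not integral at $\ell$, and $1$ if $\beta$ is unimodular at $\ell$ (\cite[Theorem 13.6]{Shi97}). In general, write $h_\ell\in\sn(b_0)\diag(a,a^{*-1})\sH(\Z_\ell)$. A change of variables replaces $\beta$ by $a^*\beta a$ and produces the factor
$$
\psi_\ell(\tr\beta b_0)\,\xi_\ell(\det a^*)^{-1}|\det a|_E^{n-s}.
$$

Let $\ell\in S$. By \eqref{lower}, $\iota(-K_\ell,1)$ lies in the big cell. Hence $b\mapsto f_\ell(\sw\sn(b))$ is supported on a fixed open compact set, on which it equals $\xi_\ell(a(b))|a(b)|_E^s$ with a fixed continuous function $a(b)$. This set is a finite union of cosets of a lattice on each of which $a(b)V_\ell$ is constant, with $V_\ell$ as in the proof of Lemma~\ref{level}. Each coset contributes either $0$, if $\beta$ is outside the dual lattice, or a term of the required shape.

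All coefficients that occur lie in the ring generated by $\Z_{(p)}$ and roots of unity of order prime to $p$, hence in $\W$.
\end{proof}

\subsection{The archimedean place}
\begin{lem}\label{Winf}
Let $\beta$ be invertible. Then $W_\infty(\beta,s)$ is holomorphic at $s=0$, and vanishes there unless $\beta>0$. If $\beta>0$, then $y^{-l/2}W_\infty(\beta,0)$ is $q^{\tr\beta T}$ times a polynomial in $y^{-1}$ of degree at most $|\lambda|$, whose constant term is
$$
c_{\kappa,\lambda}\,P(U\beta)\,(\det\beta)^{\kappa-n},\qquad c_{\kappa,\lambda}\neq0.
$$
\end{lem}
\begin{proof}
For $Z$ in the Hermitian upper half space and a polynomial $Q$, put
$$
I_Q(Z,s)=\int_{\Her(\R)}Q((Z+b)^{-1})\det(Z+b)^{-\kappa}|\det(Z+b)|^{-2s}e^{-2\pi\ii\tr\beta b}\,db .
$$
By \cite[Theorem 4.2, (4.34.K), (4.35.K)]{Shi82} (see also \cite{Wal}), $I_1(Z,s)$ and its derivatives in $Z$ continue to entire functions of $s$. Moreover, $I_1(Z,0)$ is $0$ unless $\beta>0$, and then equals $c_\kappa(\det\beta)^{\kappa-n}e^{2\pi\ii\tr\beta Z}$, where $c_\kappa\neq0$ since $\kappa\geq n$.

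Let $Q(\partial)$ be the holomorphic differential operator which multiplies $e^{\tr BZ}$ by $Q(B)$ for all matrices $B$. For $Q\in\cP_\nu$ we have, by \cite[Lemma XI.2.3]{FK},
\begin{gather*}
Q(\partial)(\det Z)^{-a}=(-1)^{|\nu|}(a)_\nu\,Q(Z^{-1})(\det Z)^{-a},\\
(a)_\nu=\prod_{i=1}^n\prod_{t=0}^{\nu_i-1}(a-i+1+t).
\end{gather*}
Hence $I_Q=(-1)^{|\nu|}(\kappa+s)_\nu^{-1}Q(\partial)I_1$. As $(\kappa)_\nu\neq0$, this is holomorphic at $s=0$, with value $(\kappa)_\nu^{-1}Q(-2\pi\ii\beta)\,I_1(Z,0)$.

The lower blocks of $\sw\sn(b)\jmath(g_\tau)$ are $y^{1/2}1_n$ and $y^{-1/2}((\Re\tau)T+b)$. With $Z=\tau T$, we get $J=y^{-1/2}(Z+b)$, and the argument of $P$ in $f_\infty$ is $1_n-2y\tau_0T(Z+b)^{-1}=1_n+4yU(Z+b)^{-1}$. Write
$$
P(1_n+4yUY)=\sum_{|\nu|\leq|\lambda|}y^{|\nu|}Q_\nu(Y),\qquad Q_\nu\in\cP_\nu .
$$
Then $W_\infty(\beta,s)=y^{n\kappa/2+ns}\sum_\nu y^{|\nu|}I_{Q_\nu}(\tau T,s)$. The only term with $|\nu|=|\lambda|$ is $Q_\lambda(Y)=P(4UY)$, and the lemma follows from the homogeneity of $P$.
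\end{proof}

\subsection{Restriction to the modular curve}
\begin{prop}\label{modular}
Let $\varphi\in\cT_\lambda$, and let $M,m$ be as in Lemma~\ref{level}. Then $\bE(\jmath(g_\tau)h_{ij},s)$ and $\bE(h_{ij}\jmath(k_p),s)$ are holomorphic at $s=0$. The function
$$
F_{ij}(\tau)=y^{-l/2}\,\bE(\jmath(g_\tau)h_{ij},0;\xi,\varphi)
$$
is a nearly holomorphic modular form of weight $l$ on $\Gamma(M)\cap\Gamma_1(p^m)$, and for $\gamma$ as in Proposition~\ref{Katz},
\begin{align}\label{CMvalue}
(F_{ij}|_l\gamma)(\tau_0)=\bE(h_{ij}\jmath(k_p),0;\xi,\varphi).
\end{align}
Up to a non-zero factor depending only on $\kappa$ and $\lambda$, the series $F_{ij}^\flat$ equals
\begin{align}\label{qexp}
\sum_{\beta>0,\ U\beta\in\bK}\varphi^\flat(U\beta)\,\xi_\fq(\det U\beta)\,(\det U\beta)^{\kappa-n}\sum_tc_t\,\xi(a_t)\;q^{\tr\beta T}.
\end{align}
\end{prop}
\begin{proof}
By \eqref{Wp} and Lemmas~\ref{Wfin} and \ref{Winf}, every Fourier coefficient \eqref{FC} is holomorphic at $s=0$. A polar Laurent coefficient of $b\mapsto\bE(\sn(b)h,s)$ is thus a continuous function with vanishing Fourier coefficients, so it is zero. This gives the first holomorphy. The same formulas show that $F_{ij}$ is a polynomial in $y^{-1}$ with holomorphic coefficients, and give \eqref{qexp}.

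By \eqref{weight}, $\bE(\jmath(g)h_{ij},s)$ is holomorphic at $0$ for all $g\in\SL_2(\R)$, with value $(F_{ij}|_lg)(\tau_0)$. For $\gamma\in\SL_2(\Z)$, automorphy gives
$$
\bE(\jmath(\gamma g)_\infty\,h_{ij},s)=\bE(\jmath(g)_\infty\,\jmath(\gamma^{-1})_\fin\,h_{ij},s).
$$
Together with Lemma~\ref{level}, this proves the invariance of $F_{ij}$ under $\Gamma(M)\cap\Gamma_1(p^m)$. With $g=1$ and $\gamma$ as in Proposition~\ref{Katz}, it proves the second holomorphy and \eqref{CMvalue}. Finally, $F_{ij}$ has moderate growth at every cusp by Cauchy's formula on a small circle around $s=0$.
\end{proof}

\section{The Eisenstein measure}
For a profinite group $\Gamma$, we identify the Iwasawa algebra $\cO[[\Gamma]]$ with the space of $\cO$-linear maps $C(\Gamma,\cO)\to\cO$.

\begin{prop}\label{measure}
There exist measures $\mu_{ij}\in\cO[[\bK\times\Z_p^2]]$, $1\leq i,j\leq r$, with the following property. Let $\xi$ be attached to $(x_1,x_2)\in\cD$, and let $\lambda$ be a partition. There is a constant $c(\xi,\lambda)\neq0$ such that, for all $i,j$ and $\varphi\in\cT_\lambda$,
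\begin{multline*}
\int\varphi^\flat(k)\,(1+x_1)^{v_1}(1+x_2)^{v_2}\,d\mu_{ij}(k,v_1,v_2)\\
=c(\xi,\lambda)\,\xi(\det g_i)^{-1}\,\bE(h_{ij}\jmath(k_p),0;\xi,\varphi).
\end{multline*}
\end{prop}
\begin{proof}
For $\beta$ with $U\beta\in\bK$, let $a_t'$ be the product of $a_t(\det g_i)^{-1}$ and the idele with component $\det U\beta\in\Z_p^\times$ at $\fq$ and $1$ elsewhere. Then
\begin{align}\label{at}
\hat\xi(a_t')=\xi(\det g_i)^{-1}\,\xi(a_t)\,\xi_\fq(\det U\beta)\,(\det U\beta)^\kappa .
\end{align}
For $\Psi\in C(\bK\times\Z_p^2,\cO)$, put
$$
\theta_{ij}(\Psi)=\sum_\beta(\det U\beta)^{-n}\sum_tc_t\,\hat\xi_0(a_t')\,\Psi(U\beta,\rho(a_t'))\;q^{\tr\beta T},
$$
where $\beta>0$, $U\beta\in\bK$ and $\tr\beta T\in M^{-1}\Z$. The $\beta$ that contribute lie in a lattice, so each power of $q$ occurs finitely often. Hence $\theta_{ij}(\Psi)\in\cO[[q^{1/M}]]=\W[[q^{1/M}]]\otimes_\W\cO$. Define $\mu_{ij}={\rm ev}\circ\theta_{ij}$.

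The integrand in the statement is a finite $\C_p$-linear combination of elements of $C(\bK\times\Z_p^2,\cO)$. By \eqref{avatar}, \eqref{at} and \eqref{qexp}, its image under $\theta_{ij}$ is $\xi(\det g_i)^{-1}F_{ij}^\flat$ times a non-zero constant depending only on $\kappa$ and $\lambda$. It remains to apply Proposition~\ref{Katz} and \eqref{CMvalue}.
\end{proof}

Let $\mathcal A=\Mat_r(\cO[[\bK]])$. Integration against $(1+X_1)^{v_1}(1+X_2)^{v_2}$ turns the matrix $(\mu_{ij})$ into a power series
$$
\mu(X_1,X_2)\in\mathcal A[[X_1,X_2]].
$$
It is essential that $\mu$ depends on no weight and on no level at $p$.

\section{Control of $\lambda$-invariants}
Let $\cC$ be the space of continuous functions $\Psi=(\Psi_i):\bK\to\C_p^r$ with the supremum norm. It is a left $\mathcal A$-module by
$$
(A\Psi)_i(k_0)=\sum_{j=1}^r\int_\bK\Psi_j(k_0k)\,dA_{ij}(k).
$$
The action is $\C_p$-linear, and $\|A\Psi\|\leq\|\Psi\|$. Consequently, a power series over $\mathcal A$ can be evaluated at points of the open unit disc of $\C_p$, giving an operator on $\cC$ of norm at most $1$, and evaluation respects products.

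\begin{prop}\label{Noeth}
There is an integer $N_0$ depending only on $\mu$ with the following property. Suppose that $0\neq\Psi\in\cC$ and that $\mu\Psi=\cL\,\Psi$ coefficientwise, with $\cL\in\C_p[[X_1,X_2]]$. Then $\cL$ has coefficients in $\cO_{\C_p}$ and satisfies Theorem~\ref{MAIN2}\,{\rm(c)}.
\end{prop}
\begin{proof}
The integrality follows from $\|A\Psi\|\leq\|\Psi\|$.

The group $\Gamma=\bK\times\Z_p$ is a uniform pro-$p$ group. By Lazard's theorem, the graded ring of $\overline{\mathbb F}_p[[\Gamma]]$ for the augmentation filtration is a commutative polynomial ring in $n^2+1$ variables (\cite[Theorem 7.24]{DDMS}, after extension of scalars). Thus $\overline{\mathbb F}_p[[\Gamma]]$ is left Noetherian. It is the reduction of $\cO[[\Gamma]]$ modulo a uniformizer $\varpi$ of $\cO$, and $\cO[[\Gamma]]$ is $\varpi$-adically complete. Hence $\cO[[\Gamma]]$ and $\Mat_r(\cO[[\Gamma]])=\mathcal A[[X_2]]$ are left Noetherian.

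Write $\mu=\sum_{a\geq0}\mu_a(X_2)X_1^a$. The left ideal of $\mathcal A[[X_2]]$ generated by all the $\mu_a$ is generated by $\mu_0,\dots,\mu_{N_1}$ for some $N_1$. So there are $B_{ab}\in\mathcal A[[X_2]]$ with
$$
\mu_a=\sum_{b=0}^{N_1}B_{ab}\,\mu_b\qquad(a\geq0).
$$
Let $|x|_p<1$ and $\cL(X,x)=\sum_al_aX^a$, so that $\mu_a(x)\Psi=l_a\Psi$. Applying the last identity to $\Psi$, we get $l_a\Psi=\sum_{b\leq N_1}l_b\,B_{ab}(x)\Psi$. Although $\Psi$ need not be an eigenvector of $B_{ab}(x)$, taking norms gives
$$
|l_a|_p\leq\max_{b\leq N_1}|l_b|_p\qquad\text{for all $a\geq0$.}
$$
If $\cL(X,x)\ne0$ and $0<R<1$, the maximum of $|l_a|_pR^a$ is therefore attained only at indices $a\leq N_1$. By Strassmann's theorem, $\cL(X,x)$ has at most $N_1$ zeros in $|X|_p\leq R$ for every $R<1$ in $|\C_p^\times|_p$, and hence in the open disc. Exchanging the variables gives a second integer $N_2$, and we take $N_0=\max(N_1,N_2)$.
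\end{proof}

\section{Proof of main results}
\subsection{Proof of Theorem~\ref{MAIN2}}
Choose a non-zero smooth form $u\in\sigma^{K^p}$. With $\varphi_j$ as in \eqref{phij}, put $\Psi=(\varphi_j^\flat)_j$. This is a non-zero element of $\cC$.

The action of $\sG(\R)$ on $\sigma$ extends to an algebraic action of $\GL_n(\C)$. For $k_0\in\bK$, let $u'$ be the translate of $u$ by $(k_0,k_0)^{-1}\in\GL_n(\C)\times\bK$. The functions \eqref{phij} attached to $u'$ are $k\mapsto\varphi_j((k_0,k_0)k)$. Indeed, the corresponding statement is clear for translates by $\sG(\R)\times\bK$, and $\sG(\R)$ is Zariski dense in $\GL_n(\C)$. In particular $u'(g_i)=\Psi_i(k_0)$.

Let $\xi$ be attached to $(x_1,x_2)\in\cD$. By Propositions~\ref{spec} and \ref{modular}, applied to a $u'$ with some $u'(g_i)\ne0$, the function $\bL(z,\sigma\times\xi^{\rm u})$ is holomorphic at $z=\frac{\kappa-n+1}2$. Applying Propositions~\ref{spec} and \ref{measure} to every $u'$, we obtain
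\begin{align}\label{eigen}
\mu(x_1,x_2)\Psi=e_\sigma\,c_\xi\,c(\xi,\lambda)\,\bL\bigl(\tfrac{\kappa-n+1}2,\sigma\times\xi^{\rm u}\bigr)\,\Psi .
\end{align}
Let $\phi$ be a continuous linear form on $\cC$ which vanishes at $\Psi$. Then $\phi(\mu\Psi)$ is a power series with bounded coefficients, that is, a bounded measure on $\Z_p^2$. By \eqref{eigen} it vanishes on all characters of finite order, so it is zero. Taking for $\phi$ the forms $\Psi'\mapsto\Psi_i(k)\Psi'_j(k')-\Psi_j(k')\Psi'_i(k)$, we see that every coefficient of $\mu\Psi$ is a multiple of $\Psi$. Define $\cL_\sigma$ by
$$
\mu\Psi=e_\sigma\,\cL_\sigma\,\Psi .
$$
Formula \eqref{eigen} at $(\zeta_1-1,\zeta_2-1)$, where $\kappa=n$ and $\xi^{\rm u}=\chi\eta_\zeta$, is (a). At $(x_0,\zeta_2-1)$ we have $\frac{\kappa-n+1}2>6n$, so $\cL_\sigma(x_0,\zeta_2-1)\ne0$ by Lemma~\ref{far}. This proves (b). The integrality and (c) follow from Proposition~\ref{Noeth}. \qed

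\subsection{Proof of Theorem~\ref{MAIN1}}\label{sec:Pf1}
It suffices to prove the theorem with $\bL$ in place of $L$, for one large set $S$. Fix an automorphic character $\nu$ of the norm-one torus of $E$ with $\nu_\infty(x)=x^{-1}$, and put $\tilde\nu(x)=\nu(x/\bar x)$. Replacing $(\sigma,\chi)$ by $(\sigma\otimes(\nu^t\circ\det),\chi\tilde\nu^{-t})$ does not change $\bL$. After shrinking $K^p$ and $\mathfrak f$ in a way that does not depend on $t$, we may thus assume that $t=0$ and $a_1(\sigma)\leq0$.

Let $\mathfrak Y$ be the set of unitary Hecke characters of infinity type $(\bar x/|x|)^n$ whose prime-to-$p$ conductor divides $\mathfrak f$. Since $\rho$ has finite kernel, $\mathfrak Y$ consists of finitely many classes modulo the characters $\eta_\zeta$. Apply Theorem~\ref{MAIN2} to one representative of each class, and let $N_0$ be the largest of the resulting constants.

Fix $\sigma$, and call $\chi'\in\mathfrak Y$ \emph{bad} if $\bL(\frac12,\sigma\times\chi')=0$. Theorem~\ref{MAIN2} gives two statements for every $\chi'\in\mathfrak Y$.
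\begin{itemize}
\item[(A)] The character $\chi'\zeta_1^{\rho_1}$ is bad for at most $N_0$ values of $\zeta_1$.
\item[(B)] If $\chi'$ is not bad, then $\chi'\zeta_2^{\rho_2}$ is bad for at most $N_0$ values of $\zeta_2$.
\end{itemize}
The characters $\zeta_1^{\rho_1}$ form a subgroup of finite index $d$ in $\fX_\fq$. By (A), for each $\chi'\in\mathfrak Y$ there are at most $dN_0$ elements $\eta\in\fX_\fq$ such that $\chi'\eta$ is bad. This proves (i).

A Dirichlet character $\omega$ of $p$-power conductor corresponds to a unique pair $(\omega_0,\zeta_2)$, where $\omega_0$ is a character modulo $p$, in such a way that $\omega\circ\Nm=(\omega_0\circ\Nm)\,\zeta_2^{\rho_2}$. Discard those $\eta\in\fX_\fq$ for which $\chi\eta\,(\omega_0\circ\Nm)$ is bad for some $\omega_0$. There are at most $(p-1)dN_0$ of them. For each remaining $\eta$, statement (B) shows that $\chi\eta\,(\omega\circ\Nm)$ is bad for at most $(p-1)N_0$ characters $\omega$. Hence the theorem holds with $N=(p-1)dN_0$. \qed

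\begin{thebibliography}{99}
\bibitem{Bou} T. Bouganis, \emph{Non-abelian $p$-adic $L$-functions and Eisenstein series of unitary groups; the CM method}, arXiv:1107.1377.
\bibitem{DJR} M. Dimitrov, F. Januszewski, A. Raghuram, \emph{$L$-functions of $\GL_{2n}$: $p$-adic properties and non-vanishing of twists}, Compos. Math. \textbf{156} (2020).
\bibitem{DDMS} J. Dixon, M. du Sautoy, A. Mann, D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.
\bibitem{Eis15} E. Eischen, \emph{A $p$-adic Eisenstein measure for unitary groups}, J. Reine Angew. Math. \textbf{699} (2015).
\bibitem{Eis20} E. Eischen, \emph{Applications of nonarchimedean developments to archimedean nonvanishing results for twisted $L$-functions}, arXiv:1708.04026.
\bibitem{EHLS} E. Eischen, M. Harris, J.-S. Li, C. Skinner, \emph{$p$-adic $L$-functions for unitary groups}, Forum Math. Pi \textbf{8} (2020).
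\bibitem{Eme} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006).
\bibitem{EPW} M. Emerton, R. Pollack, T. Weston, \emph{Variation of Iwasawa invariants in Hida families}, Invent. Math. \textbf{163} (2006).
\bibitem{FK} J. Faraut, A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford Univ. Press, 1994.
\bibitem{GPSR} S. Gelbart, I. Piatetski-Shapiro, S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. \textbf{1254}, Springer, 1987.
\bibitem{GJ} R. Godement, H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. \textbf{260}, Springer, 1972.
\bibitem{Gre} R. Greenberg, \emph{On the critical values of Hecke $L$-functions for imaginary quadratic fields}, Invent. Math. \textbf{79} (1985).
\bibitem{HLS} M. Harris, J.-S. Li, C. Skinner, \emph{$p$-adic $L$-functions for unitary Shimura varieties, I}, Doc. Math. Extra Vol. (2006).
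\bibitem{HK} J. Hoffstein, A. Kontorovich, \emph{The first non-vanishing quadratic twist of an automorphic $L$-series}, arXiv:1008.0839.
\bibitem{Katz} N. Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. \textbf{104} (1976).
\bibitem{Li} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. \textbf{428} (1992).
\bibitem{Loe} D. Loeffler, \emph{$P$-adic $L$-functions in universal deformation families}, arXiv:2003.13738.
\bibitem{Luo} W. Luo, \emph{Nonvanishing of $L$-functions for $\GL(n,\A_\Q)$}, Duke Math. J. \textbf{128} (2005).
\bibitem{Mar} D. Marcil, \emph{$p$-adic $L$-functions for $P$-ordinary Hida families on unitary groups}, arXiv:2409.03783.
\bibitem{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem{RY} M. Radziwi\l\l, L. Yang, \emph{Non-vanishing of twists of $\GL_4(\A_\Q)$ $L$-functions}, arXiv:2304.09171.
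\bibitem{Roh} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984).
\bibitem{Shi82} G. Shimura, \emph{Confluent hypergeometric functions on tube domains}, Math. Ann. \textbf{260} (1982).
\bibitem{Shi97} G. Shimura, \emph{Euler products and Eisenstein series}, CBMS Regional Conf. Ser. in Math. \textbf{93}, Amer. Math. Soc., 1997.
\bibitem{Tad} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).
\bibitem{Wal} N. Wallach, \emph{Lie algebra cohomology and holomorphic continuation of generalized Jacquet integrals}, Adv. Stud. Pure Math. \textbf{14} (1988).
\end{thebibliography}
\end{document}
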